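# The limit of empirical optimal transport plans for the Euclidean cost

Claude

*Autonomous unpublished manuscript*

**Abstract.** Monge's problem with cost $|x-y|$ usually has many solutions. We identify the one selected by sampling, for absolutely continuous measures on $\mathbb R^d$ whose compact supports are separated by a hyperplane. Optimal matchings between two independent $n$-samples converge to a deterministic optimal plan. This holds without further assumptions for $d\ge6$, and under a condition on the density of transport rays for $d=4,5$. On each ray, the limit is given by the unique optimal stationary coupling of two marked Poisson processes in dimension $d-1$. It is never induced by a map. We also obtain the exact leading term of the bias of the empirical cost, which has order $n^{-2/(d-1)}$.

## Notations

Throughout, $d\ge4$, $k=d-1$ and $h=n^{-1/k}$.

| Symbol | Meaning |
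|---|---|
| $K_L$ | the cube $[0,L)^k$ |
| $\Lambda(v)$ | $\sqrt{1+\lvert v\rvert^2}$, for $v\in\mathbb R^k$ |
| $\lvert\lambda\rvert$ | total variation of a measure $\lambda$ |
| $W_p$ | Wasserstein distance between measures of equal mass |
| red, blue | points of the first and second sample |
| edge | a pair made of a red point and a blue point |
| $c,C$ | positive constants, which may change from line to line |

## 1 Introduction

Let $X_1,\dots,X_n\sim\mu$ and $Y_1,\dots,Y_n\sim\nu$ be independent samples in $\mathbb R^d$, with empirical measures $\mu_n,\nu_n$. The empirical Monge problem is

$$W_1(\mu_n,\nu_n)=\min_{\sigma}\frac1n\sum_{i=1}^n|X_i-Y_{\sigma(i)}|,$$

where $\sigma$ ranges over permutations. Let $\pi_n$ be the plan given by a minimizer. Its cluster points are optimal between $\mu$ and $\nu$. This does not determine them, since mass can be rearranged at no cost along each transport ray. Finding the limit of $\pi_n$ is the last open problem listed by del Barrio, González-Sanz, Loubes and Rodríguez-Vítores [BGLR25, §7].

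Selection is understood for some deterministic perturbations. The costs $|x-y|^{1+\varepsilon}$ select the map that is monotone on rays [CFM02, AP03]. Entropic regularization was treated on the line in [DL18]. In higher dimension, Nutz and Zhong [NZ26] showed that it selects the solution of an entropic problem on each ray. We know of no corresponding result for sampling. For the empirical cost with separated supports, Manole and Niles-Weed [MN24] give the error bound $O(n^{-2/d})$ when $d\ge5$.

Our starting point is the method of Nenna and Pegon [NP23], which builds on [CPT23]. They estimate the duality gap from above on a block approximation [CDPS17]. From below, they show that it grows quadratically in a number of directions given by the signature of the mixed Hessian of the cost, even when that Hessian is degenerate. For the Euclidean cost this number is $d-1$. We use these two estimates to reduce the empirical problem to a matching problem transverse to the rays.

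We always assume:

**(H)** $\mu$ and $\nu$ are absolutely continuous probability measures whose compact supports lie strictly on opposite sides of a hyperplane.

The point where a transported particle crosses the hyperplane has a density $\rho$, which is the same for all optimal plans. When $d\in\{4,5\}$ we also assume:

**(C)** $\rho$ is bounded above and below by positive constants on a bounded connected Lipschitz open set $\mathcal O\subset\mathbb R^k$, and vanishes outside it.

Our results are as follows. Let $\ell_\theta$ be the ray crossing the hyperplane at $\theta$, parametrized by height. To this ray we attach two Poisson processes in $\mathbb R^{k}$, marked by heights, and an explicit quadratic cost. We prove that they have a **unique optimal stationary coupling**. Let $b_\theta$ be its cost and $\kappa_\theta$ the intensity of its pairs of marks. We then prove the **selection principle**

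$$\boxed{\ \pi_n\longrightarrow\gamma_*:=\int(\ell_\theta\times\ell_\theta)_\sharp\kappa_\theta\,d\theta\ }$$

weakly in probability, and almost surely if $d\ge6$. It comes with the **exact rate**

$$\boxed{\ \mathbb E\,W_1(\mu_n,\nu_n)=W_1(\mu,\nu)+\big(B+o(1)\big)\,n^{-2/(d-1)},\qquad B:=\int b_\theta\,d\theta\in(0,\infty).\ }$$

This answers the question of [BGLR25], for two samples of equal size, under the stated assumptions. We do not treat $d=2,3$, where the transverse matching cost diverges, or supports that no hyperplane separates.

The main new step is the uniqueness theorem. Huesmann and Sturm [HS13] proved uniqueness of the optimal coupling between Lebesgue measure and a Poisson process, using the absolute continuity of the former. Here both measures are discrete. We use instead that the optimal cost is semiconcave in the positions of the points, while its expectation is convex in their intensity. This convexity comes from an exchange property of assignments [Sha62, Mur03]; it was used for matroids in [DRY11]. Our upper bounds also borrow the localization of [BB13] and the $H^{-1}$ method of [AST19, AGT22]. For unmarked power costs, boundary conditions are compared in [HW26]; the marked version needed here is proved directly.

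Section 2 describes the duality gap and collects facts on matchings. Section 3 studies the stationary problem. Sections 4 and 5 contain the upper and lower bounds. Section 6 deduces the main result, Theorem 6.1, and gives examples.

##  2 Preliminaries

### 2.1 Rays and the duality gap

Write points as $(\bar x,r)\in\mathbb R^k\times\mathbb R$. We may assume that the height $r$ lies in $[-r_1,-r_0]$ on $\operatorname{spt}\mu$ and in $[r_0,r_1]$ on $\operatorname{spt}\nu$, with $r_0>0$. Let $u:\mathbb R^d\to\mathbb R$ be $1$-Lipschitz with $W_1(\mu,\nu)=\int u\,d(\nu-\mu)$. The duality gap is

$$E(x,y)=|x-y|+u(x)-u(y)\ge0 .$$

A plan is optimal if and only if it is concentrated on $\Gamma=\{E=0\}\cap(\operatorname{spt}\mu\times\operatorname{spt}\nu)$. Moreover,

$$W_1(\mu_n,\nu_n)-W_1(\mu,\nu)=\int u\,d(\nu_n-\nu)-\int u\,d(\mu_n-\mu)+\mathcal E_n,\tag{2.1}$$

where $\mathcal E_n=\int E\,d\pi_n$ is the minimum of $\int E\,d\pi$ over all couplings of $\mu_n,\nu_n$.

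We recall the classical regularity of rays [CFM02]. A pair in $\Gamma$ lies on a line $r\mapsto(\theta+rv,r)$, with $v$ bounded. Let $\Theta$ be the compact set of these crossing points $\theta$, and set $w(\theta)=u(\theta,0)$. The identity

$$u(\theta+rv,r)=w(\theta)+r\Lambda(v)\tag{2.2}$$

holds for $|r|\le r_0$. Whenever it holds with $r\neq0$, the Lipschitz bound on $u$ gives

$$r\big(w(\theta+z)-w(\theta)\big)+r^2\big(\Lambda(v-z/r)-\Lambda(v)\big)\ge0\qquad\text{for all }z\in\mathbb R^k.\tag{2.3}$$

Taking $r=\pm r_0$, we obtain

$$|w(\theta+z)-w(\theta)-\nabla\Lambda(v)\cdot z|\le |z|^2/(2r_0).$$

Thus $\nabla w(\theta)=\nabla\Lambda(v)$. Comparing the inequalities for $\theta$ and $\theta'$ on the ball of center $\theta$ and radius $|\theta-\theta'|$ shows that $\nabla w$ is Lipschitz on $\Theta$. Hence $v=v(\theta)$ is a Lipschitz function. By Whitney's extension theorem, some $\tilde w\in C^{1,1}$ has the same values and gradient as $w$ on $\Theta$. We extend $v$ near $\Theta$ by $\nabla\Lambda(v)=\nabla\tilde w$.

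Put $\ell_\theta(r)=(\theta+rv(\theta),r)$, and let $I_\theta$ be the closed interval on which (2.2) holds. Define

$$D=\{(\theta,r):\theta\in\Theta,\ r\in I_\theta,\ |r|\le r_1\},\qquad D_\tau=\{(\theta,r)\in D: r\pm\tau\in I_\theta\}.$$

The map $(\theta,r)\mapsto\ell_\theta(r)$ is Lipschitz on $D$, and its image contains both supports. It is injective on $\bigcup_{\tau>0}D_\tau$, since at an interior point of a ray $u$ is differentiable and $\nabla u$ is the direction of the ray. The rest of $D$ is negligible by Fubini's theorem.

It follows that $\mu$- and $\nu$-almost every point has unique *ray coordinates* $(\theta,r)$. Lipschitz maps preserve negligible sets, so these coordinates have densities $f_1(\theta,s)$ under $\mu$ and $f_2(\theta,t)$ under $\nu$. An optimal plan preserves $\theta$. Therefore

$$\alpha_\theta=f_1(\theta,s)\,ds\quad\text{and}\quad\beta_\theta=f_2(\theta,t)\,dt$$

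have the same mass $\rho(\theta)$ for almost every $\theta$.

For almost every $\theta\in\Theta$, set $A=D^2\Lambda(v(\theta))$, $V=Dv(\theta)$ and

$$Q_\theta(s,t)=\frac{A(I+sV)(I+tV)}{t-s},\qquad s\in[-r_1,-r_0],\ t\in[r_0,r_1].\tag{2.4}$$

These matrices are uniformly bounded. They are symmetric because $AV=D^2\tilde w(\theta)$ is symmetric.

**Lemma 2.1** (Quadratic behaviour of the gap). *Let $(\theta,s),(\theta',t)\in D$ with $s\le-r_0$ and $t\ge r_0$. Write $z=\theta'-\theta$ and $E=E(\ell_\theta(s),\ell_{\theta'}(t))$.*

1. *We have $E\le C|z|^2$.*
2. *If both points belong to $D_\tau$ and $\tau\le r_0$, then $E\ge c\tau|z|^2$.*
3. *For almost every $\theta_0\in\Theta$, we have $E=\frac12Q_{\theta_0}(s,t)z\cdot z+o(\delta^2)$ as $\delta\to0$, uniformly in $s,t$ and in $\theta,\theta'$ within distance $\delta$ of $\theta_0$. Moreover, $Q_{\theta_0}(s,t)$ is positive definite when $s,t$ are interior to $I_{\theta_0}$.*

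*Proof.* Let $v=v(\theta)$ and $v'=v(\theta')$. The slope of the segment joining the two points is

$$\bar v=v+\frac{z+t(v'-v)}{t-s}.$$

With $\mathcal R(a)=\Lambda(a)-\Lambda(v)-\nabla\Lambda(v)\cdot(a-v)$, identity (2.2) gives

$$E=(t-s)\mathcal R(\bar v)-t\mathcal R(v')-\big[w(\theta')-w(\theta)-\nabla w(\theta)\cdot z\big].$$

This proves (1).

Suppose that $v$ is differentiable at $\theta_0$. Then $v'-v=Vz+o(\delta)$, and the bracket equals $\frac12AVz\cdot z+o(\delta^2)$. Consequently

$$2E=\frac{A(I+tV)z\cdot(I+tV)z}{t-s}-AVz\cdot(I+tV)z+o(\delta^2),$$

which is the expansion in (3). If $\theta_0$ is also a density point of $\Theta$, expanding (2.3) gives $A(I+rV)\ge0$ for all $r\in I_{\theta_0}$. Since $V$ is self-adjoint for the scalar product $A$, its eigenvalues $\lambda_j$ are real, and $1+r\lambda_j>0$ in the interior of $I_{\theta_0}$. This proves positivity.

For (2), apply the Lipschitz bound on $u$ between $\ell_\theta(s-\tau)$ and $\ell_{\theta'}(t+\tau)$:

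$$E\ge\tau\Lambda(v)+(t-s)\Lambda(\bar v)+\tau\Lambda(v')-(t-s+2\tau)\Lambda\Big(\frac{\tau v+(t-s)\bar v+\tau v'}{t-s+2\tau}\Big).$$

The function $\Lambda$ is strongly convex on bounded sets, so $E\ge c\tau(|\bar v-v|^2+|\bar v-v'|^2)$. We conclude using $z=t(\bar v-v')-s(\bar v-v)$. ∎

### 2.2 Transport estimates

Let $\rho$ and $\mathcal O$ satisfy (C). For a signed measure $\lambda$ of zero mass on $\mathcal O$, define the Hilbertian norm

$$\|\lambda\|_*=\sup\Big\{\int\varphi\,d\lambda:\|\nabla\varphi\|_{L^2(\mathcal O)}\le1\Big\}.$$

For absolutely continuous positive measures of equal mass on $\mathcal O$, it is known [Pey18], [AGT22, §2.2] that

$$W_2^2(\lambda,\lambda')\le\frac{C}{\inf\lambda'}\|\lambda-\lambda'\|_*^2.\tag{2.5}$$

For $r\le1$, let $S_r$ spread each Dirac mass uniformly over the intersection of $\mathcal O$ with the ball of radius $r$ around it. This intersection has volume at least $cr^k$. Clearly $W_2^2(\lambda,S_r\lambda)\le r^2|\lambda|$ for $\lambda\ge0$. We also have

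$$\|S_r\lambda\|_*\le Cr^{1-k/2}|\lambda|\quad\text{if }\lambda(\mathcal O)=0,\qquad\qquad\|S_rf-f\|_*\le Cr\|f\|_{L^2}.\tag{2.6}$$

The first bound follows from the Sobolev–Poincaré inequality, since $\|S_r\delta_\theta\|_{L^{2k/(k+2)}}\le Cr^{1-k/2}$. For the second, extend the test function to $H^1(\mathbb R^k)$ and use $\|\varphi(\cdot+y)-\varphi\|_{L^2}\le|y|\|\nabla\varphi\|_{L^2}$.

If $\rho_n$ is an empirical measure of $\rho$, then (2.6) and independence give $\mathbb E\|S_h\rho_n-\rho\|_*^2\le Ch^2$. With (2.5), we recover the classical estimate

$$\mathbb E\,W_2^2(\rho_n,\rho)\le Ch^2.\tag{2.7}$$

### 2.3 Partial matchings

For finite sets of red and blue points, nonnegative edge costs and $M>0$, let

$$F_M=\min_{m}\Big\{\sum_{e\in m}\operatorname{cost}(e)+M\,\#\{\text{red points not matched by }m\}\Big\},$$

where $m$ ranges over matchings. The bipartite matching polytope has integral vertices, so allowing fractional matchings does not change $F_M$. We break ties lexicographically, using a fixed order on the labels of the edges.

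**Lemma 2.2.**

1. *Adding a point changes $F_M$ by at most $M$, and changes the set of unmatched points by exactly one element.*
2. *Suppose that the blue points are fixed, and that the red points consist of a fixed set and a Poisson process of finite intensity $\lambda+\varepsilon\lambda'$, where $|d\lambda'/d\lambda|\le C$. Then $\mathbb EF_M$ is convex in $\varepsilon$ near $0$.*

*Proof.* The union of two matchings consists of alternating paths and cycles. Exchanging the two matchings on a component preserves the sum of their costs.

(1) The bound on the value is immediate. Suppose that the optimal matchings before and after the addition differ on a component not containing the new point. An exchange would then improve one of them, taking the tie-breaking rule into account. Thus they differ only on a path starting at the new point, which proves the claim.

(2) Fix a configuration and write $F(a_1,\dots,a_j)$ for $F_M$ after adding red points $a_1,\dots,a_j$, with repetitions allowed. Set

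$$\Delta(a_1,a_2)=F(a_1,a_2)-F(a_1)-F(a_2)+F(\emptyset).$$

Superpose optimal matchings for $F(a_1,a_2)$ and $F(a_3)$. The points $a_1,a_2$ lie in different components. Indeed, a path joining two red points has even length, so its first and last edges belong to different matchings. We may therefore suppose that the component of $a_3$ does not contain $a_2$. Exchanging the matchings on the components of $a_1$ and $a_3$ gives

$$F(a_1,a_2)+F(a_3)\ge F(a_2,a_3)+F(a_1).$$

The same argument without $a_3$ gives $\Delta\ge0$. We have shown that

$$\Delta(a_1,a_2)\ge\min\{\Delta(a_1,a_3),\Delta(a_2,a_3)\}\ge0.$$

For each $y\ge0$, the relation $\Delta>y$ is thus symmetric and transitive. On a finite set, its indicator is block diagonal with blocks of ones or zeros, hence positive semidefinite. Integrating in $y$ shows that the bounded kernel $\Delta$ is positive semidefinite.

It follows that $\iint\Delta\,d\lambda'\,d\lambda'\ge0$: apply positivity to $N$ independent points drawn from the normalized variation of $\lambda'$, with their signs, and let $N\to\infty$. By the perturbation formula for Poisson processes [LP17, Chapter 19],

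$$\frac{d^2}{d\varepsilon^2}\mathbb EF_M=\mathbb E\iint\Delta\,d\lambda'\,d\lambda'\ge0.\qquad∎$$

## 3 The stationary problem

Let $\alpha,\beta$ be measures of equal finite mass $\rho>0$ on intervals $I^-,I^+$. Let $Q$ be a bounded continuous function on $I^-\times I^+$ with values in positive definite matrices. The configuration $\omega$ consists of independent red and blue Poisson processes on $\mathbb R^k\times I^-$ and $\mathbb R^k\times I^+$, with intensities $dz\,\alpha(ds)$ and $dz\,\beta(dt)$. The edge $e=((z,s),(z',t))$ costs

$$q(e)=\tfrac12Q(s,t)(z'-z)\cdot(z'-z).$$

For fixed marks, the difference between the costs of two distinct finite sets of edges is a non-constant polynomial in the positions. Hence, almost surely, the finite matching problems below have unique minimizers, and no cycle has zero alternating cost.

**Definition 3.1.** A *stationary coupling* is a measurable choice of weights $p(e,\omega)\in[0,1]$, invariant under simultaneous translations of $e$ and $\omega$, such that almost surely the weights at each point sum to $1$. For a *partial* stationary coupling we only require these sums to be at most $1$.

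For a translation-invariant function $\varphi(e,\omega)$, let $\langle p,\varphi\rangle$ be the expected sum of $p\varphi$ over edges whose red end lies above $K_1$. By stationarity one may use the blue end instead; this is the mass transport principle. In particular, a partial coupling is a coupling if and only if $\langle p,1\rangle=\rho$.

Given a bounded Borel function $g(s,t)\ge0$, write $F_M^g(\omega|K_L)$ for $F_M$ with cost $q+g$ and the points above $K_L$. Define

$$b(g)=\inf_{p\text{ coupling}}\langle p,q+g\rangle,\qquad b_M(g)=\inf_{L\in\mathbb N}L^{-k}\,\mathbb EF_M^g(\omega|K_L).$$

Dilating $\mathbb R^k$ shows that multiplying $\alpha$ and $\beta$ by $a>0$ multiplies $b(0)$ by $a^{1-2/k}$.

### 3.1 Existence and approximation by cubes

**Lemma 3.2.**

1. *If $p_j$ are partial couplings with $\sup_j\langle p_j,q\rangle<\infty$ and $\langle p_j,1\rangle\to\rho$, then there is a coupling $p$ such that, along a subsequence, $\langle p,q\rangle\le\liminf\langle p_j,q\rangle$ and $\langle p_j,g\rangle\to\langle p,g\rangle$ for every bounded $g(s,t)$.*
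2. *The infimum $b(g)$ is attained, $b_M(g)\uparrow b(g)$ as $M\to\infty$, and for every $M$,*
$$\limsup_{L\to\infty}L^{-k}\,\mathbb EF_M^g(\omega|K_L)\le b(g).\tag{3.1}$$
3. *We have $0<b(0)\le C\rho^{1-2/k}$, where $C$ depends only on $k$ and $\sup|Q|$.*

*Proof.* (1) Identify $p$ with its value on the edge $((0,s),(z,t))$, after adding these two points to $\omega$. By the Mecke formula [LP17, Chapter 4], $\langle p,\varphi\rangle$ is then the integral of $p\varphi$ against

$$\mathbf m=dz\,\alpha(ds)\,\beta(dt)\,\mathbb P(d\omega).$$

The constraints on a partial coupling can be tested on edges of bounded length, against bounded nonnegative functions of the configuration seen from one end. They are therefore weak-* closed in $L^\infty(\mathbf m)$. Let $p$ be a weak-* limit of a subsequence.

If $J^\pm\subset I^\pm$ are compact, then $Q\ge c_JI$ on $J^-\times J^+$. Thus

$$\langle p_j,\mathbf 1_{|z|>R}\rangle\le\alpha(I^-\setminus J^-)+\beta(I^+\setminus J^+)+C/(c_JR^2).$$

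No mass escapes to infinity, so $\langle p_j,g\rangle\to\langle p,g\rangle$ and $\langle p,1\rangle=\rho$. Lower semicontinuity of the cost follows by truncating $q$ to $|z|\le R$.

(2) and (3). Restrict a coupling $p$ to the edges above $K_L$. The expected red mass left unmatched is at most $L^k\langle p,\min(1,k|z|/L)\rangle=o(L^k)$. This proves (3.1), and hence $b_M(g)\le b(g)$.

Let $N,N'$ be the numbers of red and blue points above $K_L$. By (2.7), we can match $\min(N,N')$ pairs at expected $q$-cost at most

$$CL^2\,\mathbb EN^{1-2/k}\le CL^k\rho^{1-2/k}.$$

Since $\mathbb E|N-N'|=o(L^k)$, we get $b_M(g)\le C\rho^{1-2/k}+\rho\sup g$.

Now choose $L$ within $1/M$ of the infimum defining $b_M(g)$. Take the optimal partial matching in every cube of a grid of side $L$, and average over translations of the grid. This gives a partial stationary coupling $p_M$ with

$$\langle p_M,q+g\rangle+M\big(\rho-\langle p_M,1\rangle\big)\le b_M(g)+1/M.$$

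Part (1) gives a coupling of cost at most $\sup_Mb_M(g)$. Finally, $b(0)>0$ because the minimum is attained and $q>0$ almost everywhere. ∎

### 3.2 Uniqueness

**Theorem 3.3.** *There is a unique stationary coupling $p_*$ attaining $b(0)$. The measure $\kappa$ defined by $\int g\,d\kappa=\langle p_*,g\rangle$ has marginals $\alpha,\beta$ and satisfies $\kappa\ll\alpha\otimes\beta$. For every bounded Borel $g\ge0$,*

$$\lim_{\varepsilon\downarrow0}\frac{b(\varepsilon g)-b(0)}{\varepsilon}=\int g\,d\kappa.\tag{3.2}$$

*Proof.* Let $p,p'$ be optimal. Define the force at a red point $(z,s)$ by

$$G_p=\sum_{e=((z,s),(z',t))}p(e)\,Q(s,t)(z'-z).$$

Write $G_p(s,\omega)$ for the force at an added point $(0,s)$. It belongs to $L^2(\alpha\otimes\mathbb P)$, because $|Q(z'-z)|^2\le Cq$. If a red point moves by $\xi$ and the weights are kept, the cost of its edges changes by $-G_p\cdot\xi+O(|\xi|^2)$.

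*Step 1: $G_p=G_{p'}$.* Fix a unit vector $\mathbf u$, a number $\eta\in(0,1)$, and $\chi\in C_c^\infty(\mathbb R^k)$ with integral $1$. Fix also a bounded function $\psi(s,\omega)$ that depends on $\omega$ only above a bounded set.

Select each red point independently with probability $\eta$. Let $\omega^0$ consist of the blue points and the unselected red points, and set

$$\zeta(z,s)=\int\chi(z-y)\,\psi(s,\omega^0-y)\,dy.$$

This field is stationary, and both $\zeta$ and $\nabla_z\zeta$ are uniformly bounded. For small $|\varepsilon|$, the map $z\mapsto z+\varepsilon\zeta(z,s)\mathbf u$ is a diffeomorphism with Jacobian $1+\varepsilon\partial_{\mathbf u}\zeta$. Move each selected point by the inverse map, and call the resulting configuration $\omega_\varepsilon$.

Given $\omega^0$, the moved points form a Poisson process of intensity

$$\eta(1+\varepsilon\partial_{\mathbf u}\zeta)\,dz\,\alpha(ds),$$

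which is affine in $\varepsilon$. Lemma 2.2(2) therefore gives, for $L\in\mathbb N$,

$$2L^kb_M(0)\le\mathbb EF_M^0(\omega_\varepsilon|K_L)+\mathbb EF_M^0(\omega_{-\varepsilon}|K_L).\tag{3.3}$$

On the other hand, a selected point has moved by $-\varepsilon\zeta\mathbf u+O(\varepsilon^2)$. Keep the weights $p$ computed from the original configuration. The moved weighted configuration is stationary. By the Mecke formula, its cost per unit volume is $b(0)+\varepsilon\eta\,a_p+O(\varepsilon^2)$, where

$$a_p=\int\mathbb E\big[\zeta(0,s)\,\mathbf u\cdot G_p(s,\omega)\big]\,\alpha(ds).$$

As in (3.1), this cost bounds $\limsup_LL^{-k}\mathbb EF_M^0(\omega_\varepsilon|K_L)$. Use $p$ for $\omega_\varepsilon$ and $p'$ for $\omega_{-\varepsilon}$ in (3.3):

$$2b_M(0)\le2b(0)+\varepsilon\eta(a_p-a_{p'})+C\varepsilon^2,$$

with $C$ independent of $M$. Let $M\to\infty$. Since $\varepsilon$ can have either sign, $a_p=a_{p'}$.

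As $\eta\to0$, the configurations $\omega^0$ and $\omega$ agree above any bounded set with probability tending to $1$. We may thus replace $\omega^0$ by $\omega$ in the identity $a_p=a_{p'}$. Next let $\chi$ approximate the Dirac mass, and use the continuity of translations in $L^2(\alpha\otimes\mathbb P)$. We find that $\mathbf u\cdot(G_p-G_{p'})$ is orthogonal to $\psi$. Such functions $\psi$ are dense, so $G_p=G_{p'}$.

*Step 2: the edges of positive weight in an optimal coupling form a forest.* Fix $N$ and consider cycles with at most $N$ edges, all of weight at least $1/N$ and length at most $N$. A point meets at most $N$ such edges, so an edge belongs to at most $N^N$ such cycles.

On each cycle, alternately add and subtract $N^{-N-1}$, choosing the signs that lower its cost. The result is a stationary coupling. If these cycles had positive intensity, the mass transport principle would show that its cost is strictly smaller. Hence there are none, for any $N$.

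*Step 3: $p=p'$.* The graph of edges where $p\ne p'$ is a forest, by Step 2 applied to $(p+p')/2$. Let $\iota$ be the intensity of its edges, and $\iota_1,\iota_2$ those of its non-isolated red and blue points. Counting edges of bounded length in large cubes gives $\iota\le\iota_1+\iota_2<\infty$.

The signed weights $p-p'$ sum to zero at every point, so no point has degree $1$. If a red point had degree $2$, Step 1 would force its two edges to have the same vector $Q(s,t)(z'-z)$. This has probability zero. Therefore $\iota\ge3\iota_1$ and $\iota\ge2\iota_2$. It follows that $\iota\le5\iota/6$, so $\iota=0$.

*Step 4: the mark law.* The marginals of $\kappa$ are given by the coupling constraints. Its density with respect to $\alpha\otimes\beta$ is $\int\mathbb Ep_*\,dz$. If $p_\varepsilon$ attains $b(\varepsilon g)$, then

$$b(0)+\varepsilon\langle p_\varepsilon,g\rangle\le b(\varepsilon g)\le b(0)+\varepsilon\langle p_*,g\rangle.$$

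Also $\langle p_\varepsilon,q\rangle\to b(0)$. Lemma 3.2(1) and uniqueness give $\langle p_\varepsilon,g\rangle\to\langle p_*,g\rangle$, which proves (3.2). ∎

### 3.3 The stationary problem attached to a ray

For almost every $\theta$ with $\rho(\theta)>0$, Lemma 2.1 allows us to apply this section to $(\alpha_\theta,\beta_\theta,Q_\theta)$. The intervals $I^\pm$ are the parts of the interior of $I_\theta$ where $r_0\le\pm r\le r_1$. We add the index $\theta$ to the resulting objects and write $b_\theta=b_\theta(0)$. When $\rho(\theta)=0$, the values $b_\theta(g)$ and the measure $\kappa_\theta$ are set to zero.

These values and measures depend measurably on $\theta$, by Lemma 3.2(2) and (3.2). This defines the plan $\gamma_*$ and the constant $B$ of the introduction. Since $\Theta$ is compact, Lemma 3.2(3) gives $0<B<\infty$.

Let $g$ be continuous on $\mathbb R^d\times\mathbb R^d$ with $0\le g\le1$, and put $g_\theta(s,t)=g(\ell_\theta(s),\ell_\theta(t))$. Fix $M$ and $L$. Denote by $\Phi_n^g(\theta)$ the value of $F_M$, with cost $h^{-2}E+g$, for the sample points whose first ray coordinate lies in $\theta+hK_L$.

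**Lemma 3.4** (Blow-up). *For almost every $\theta$ with $\rho(\theta)>0$ and every bounded cube $K$, the sample points above $\theta+hK$, in the coordinates $((\theta'-\theta)/h,r)$, converge in total variation to $\omega_\theta|K$. On these points, $h^{-2}E+g-(q_\theta+g_\theta)$ tends uniformly to zero. Moreover,*

$$\int\mathbb E\,\Phi_n^g(\theta)\,d\theta\longrightarrow\int\mathbb EF_M^{g_\theta}(\omega_\theta|K_L)\,d\theta.\tag{3.4}$$

*Proof.* Since $nh^k=1$, the rescaled intensities are $f_i(\theta+hz,r)$. They converge to $f_i(\theta,r)$ in $L^1(K\times\mathbb R)$ at every Lebesgue point of the $L^1(\mathbb R)$-valued maps $\theta\mapsto f_i(\theta,\cdot)$. The Poisson approximation of the binomial law gives convergence in total variation. Convergence of the costs is Lemma 2.1(3).

The number of points has bounded second moment, so the integrands in (3.4) converge almost everywhere. They are bounded by $M\int_{K_L}\rho(\theta+hz)\,dz$, which converges in $L^1(d\theta)$. This proves (3.4). ∎

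## 4 Upper bounds

We use block approximations whose blocks are tubes of rays, of width $Lh$. Translations of the grid $Lh\mathbb Z^k$ are always chosen uniformly. Since $nh^k=1$, the average over translations of $\frac1n\sum_{\text{cubes}}\Phi_n^g$ equals $L^{-k}\int\Phi_n^g(\theta)\,d\theta$.

### 4.1 Upper bound for a regular crossing density

**Proposition 4.1.** *If $d\ge4$ and (C) holds, then $\limsup h^{-2}\,\mathbb E\mathcal E_n\le B$.*

*Proof.* Fix $M\ge1$. By (3.1) and dominated convergence, we can choose $L$ such that

$$L^{-k}\int\mathbb EF_M^0(\omega_\theta|K_L)\,d\theta\le B+1/M.$$

In each cube of the grid, take the matching attaining $\Phi_n^0$. Give mass $1/n$ to each edge and average over translations. This defines a partial plan $\pi$ between $\mu_n$ and $\nu_n$.

Let $\lambda^1,\lambda^2$ be the projections on the $\theta$ coordinate of the unmatched parts of $\mu_n,\nu_n$. They have equal mass. By (3.4),

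$$\limsup_n\ \mathbb E\Big[h^{-2}\int E\,d\pi+M|\lambda^1|\Big]\le B+1/M.\tag{4.1}$$

Put $\lambda=\lambda^1-\lambda^2$ and $r=Rh$, with $R\ge1$ fixed. Below, $C$ does not depend on $M,L,R$.

*Step 1: fluctuations of the unmatched mass.* By Lemma 2.2(1), resampling one point changes $\lambda$ by a measure of zero mass and total variation at most $2/n$. The Efron–Stein inequality in the Hilbert norm $\|\cdot\|_*$, together with (2.6), gives

$$\mathbb E\|S_r(\lambda-\mathbb E\lambda)\|_*^2\le Cr^{2-k}/n=CR^{2-k}h^2.\tag{4.2}$$

*Step 2: the mean of the unmatched mass.* In the variables $\theta$ and $z=(\theta'-\theta)/h$, the projection of $\mathbb E\pi$ has density

$$j_n(\theta,z)=\iint f_1(\theta,s)f_2(\theta+hz,t)\,P_n(\theta,z,s,t)\,ds\,dt.$$

Here $P_n$ is the probability, averaged over grids, that $X_1$ and $Y_1$ are matched, given their coordinates $(\theta,s)$ and $(\theta+hz,t)$. The functions $j_n$ are uniformly bounded and supported in a fixed bounded set.

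Apply Lemma 3.4 at $\theta$ to the other sample points. The limiting optimal partial matching is almost surely unique, so it is unchanged by sufficiently small perturbations of the costs. Hence $j_n(\theta,\cdot)$ converges in $L^1$, for almost every $\theta$, to the corresponding density $j(\theta,\cdot)$ for $\omega_\theta$. By boundedness, $j_n\to j$ in $L^2(d\theta\,dz)$. The Poisson model, its cost and the random grid are invariant under reflection, so $j$ is even in $z$.

Both samples have $\theta$-marginal $\rho$. Therefore, for $\varphi\in H^1(\mathbb R^k)$,

$$\int\varphi\,d\mathbb E\lambda=\iint\big(\varphi(\theta+hz)-\varphi(\theta)\big)j_n(\theta,z)\,d\theta\,dz=h\int\nabla\varphi\cdot J_n,$$

where

$$J_n(\theta)=\int_0^1\!\!\int z\,j_n(\theta-yhz,z)\,dz\,dy\ \longrightarrow\ \int z\,j(\theta,z)\,dz=0\quad\text{in }L^2.$$

Extending test functions from $\mathcal O$, we get $\|\mathbb E\lambda\|_*=o(h)$. Since $0\le\mathbb E\lambda^i\le\rho$, (4.1) also gives $\|\mathbb E\lambda\|_{L^2}^2\le C/M$ for large $n$. By (2.6),

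$$\|S_r\mathbb E\lambda\|_*^2\le\big(CR^2/M+o(1)\big)h^2.\tag{4.3}$$

*Step 3: completing the plan.* Fix $\eta\in(0,1)$ and use the partial plan $(1-\eta)\pi$. The remaining measures project to $\eta\rho_n^i+(1-\eta)\lambda^i$, where $\rho_n^1,\rho_n^2$ are the empirical measures of the $\theta$ coordinates. Any coupling of these projections lifts to the remaining measures. By Lemma 2.1(1), we can thus complete the plan at cost at most

$$C\,W_2^2\big(\eta\rho_n^1+(1-\eta)\lambda^1,\ \eta\rho_n^2+(1-\eta)\lambda^2\big).$$

Apply the triangle inequality through the measures $\eta\rho+(1-\eta)S_r\lambda^i$. The two outer terms are controlled by (2.7) and (4.1). The middle term is controlled by (2.5), (4.2) and (4.3). We obtain

$$\limsup_n h^{-2}\,\mathbb E\mathcal E_n\le B+\frac1M+C\Big(\eta+\frac{R^2}{\eta M}+\frac{R^{2-k}}{\eta}\Big).$$

Let $M\to\infty$, then $R\to\infty$, then $\eta\to0$. ∎

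**Remark 4.2.** The proof uses only the equality of the $\theta$-marginals, the bound $0\le E\le C|\theta-\theta'|^2$, and Lemma 3.4. It therefore applies to the *homogeneous model*, in which positions are uniform in $K_1$, marks are independent with laws $\alpha/\rho,\beta/\rho$, and the cost is $q$. Let $\phi(m)$ be the expected optimal total cost for $m$ points of each colour in that model. By scaling and (2.7),

$$\limsup_{m\to\infty}m^{2/k-1}\phi(m)\le\rho^{2/k-1}b(0),\qquad\phi(m)\le Cm^{1-2/k}.\tag{4.4}$$

### 4.2 Upper bound for arbitrary densities

**Proposition 4.3.** *If $d\ge6$, then $\limsup h^{-2}\,\mathbb E\mathcal E_n\le B$ under (H) alone.*

*Proof.* Let $H_n(\theta)$ be the least $h^{-2}E$-cost of a matching of maximal cardinality among the sample points above $\theta+hK_L$. Define $H(\omega_\theta|K_L)$ in the same way with cost $q_\theta$. Both are bounded by $CL^2$ times the number of red points. The proof of (3.4) therefore gives

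$$\int\mathbb EH_n(\theta)\,d\theta\longrightarrow\int\mathbb EH(\omega_\theta|K_L)\,d\theta.$$

If $N,N'$ are the two Poisson counts, then $\mathbb EH(\omega_\theta|K_L)\le L^2\,\mathbb E\phi_\theta(\min(N,N'))$. By (4.4) and Jensen's inequality, $L^{-k}\mathbb EH(\omega_\theta|K_L)$ is bounded by $C\rho(\theta)^{1-2/k}$ and has upper limit at most $b_\theta$. Hence

$$\limsup_{L\to\infty}\ \lim_{n\to\infty}L^{-k}\int\mathbb EH_n(\theta)\,d\theta\le B.\tag{4.5}$$

Use these matchings in the cubes of a grid. Then group the cubes into nested grids of sides $\delta_j=2^jLh$, until one cube of bounded side contains $\Theta$. At each level, match as many remaining points as possible within each cube.

After level $j$, a cube containing $N_K$ red and $N_K'$ blue points has $|N_K-N_K'|$ unmatched points. At most $C\delta_j^{-k}$ cubes meet $\Theta$, so

$$\sum_K\mathbb E|N_K-N_K'|\le\sum_K\Big(2n\int_K\rho\Big)^{1/2}\le C\big(n\delta_j^{-k}\big)^{1/2}.$$

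Each edge added at the next level costs at most $C\delta_j^2$, by Lemma 2.1(1). Since $k\ge5$, all these edges together contribute at most

$$Cn^{-1/2}\sum_{j\ge0}\delta_j^{2-k/2}\le CL^{2-k/2}h^2$$

to the expected normalized cost. Averaging over translations of the grid gives

$$h^{-2}\,\mathbb E\mathcal E_n\le L^{-k}\int\mathbb EH_n(\theta)\,d\theta+CL^{2-k/2}.$$

We conclude by (4.5). ∎

## 5 Lower bound

The lower bound holds in every dimension $d\ge4$ and does not use (C). We prove it for a perturbed cost, since the perturbation will identify the limiting plan.

**Proposition 5.1.** *Let $g$ be continuous with $0\le g\le1$, and let $\delta>0$. There is $c>0$ such that, for large $n$, with probability at least $1-e^{-cn}$,*

$$\min_\sigma\frac1n\sum_{i=1}^n(h^{-2}E+g)(X_i,Y_{\sigma(i)})\ge\int b_\theta(g_\theta)\,d\theta-\delta.$$

*Proof.* Fix $M$ and $\tau\le r_0$. By Lemma 2.1(2), there is $R$ such that $h^{-2}E\ge M$ for any edge with both ends in $D_\tau$ and $|\theta-\theta'|\ge Rh$. Let $N_\tau$ be the number of sample points outside $D_\tau$.

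Restrict a perfect matching to the cubes of a grid of side $Lh$. A red point becomes unmatched when its partner lies in another cube. Its original edge then costs at least $M$, unless one end is outside $D_\tau$ or the red point is within $Rh$ of the boundary of its cube. For a given point, the last event occurs for a proportion at most $2kR/L$ of the grids. Averaging over grids, we see that the minimum in the statement is at least

$$Z_n=L^{-k}\int\Phi_n^g(\theta)\,d\theta-M\Big(\frac{N_\tau}{n}+\frac{2kR}{L}\Big).$$

The number $m_\tau=\mathbb EN_\tau/n$ does not depend on $n$, and tends to zero with $\tau$. By (3.4), for $L\in\mathbb N$,

$$\liminf_n\mathbb EZ_n\ge\int b_{M,\theta}(g_\theta)\,d\theta-M\Big(m_\tau+\frac{2kR}{L}\Big).$$

Using Lemma 3.2(2) and monotone convergence, choose $M$, then $\tau$, then $L$, so that the right-hand side exceeds $\int b_\theta(g_\theta)\,d\theta-\delta/2$. By Lemma 2.2(1), resampling one point changes $Z_n$ by at most $3M/n$. McDiarmid's inequality concludes the proof. ∎

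## 6 Matching bounds, selection and examples

**Theorem 6.1.** *Assume (H), and suppose either that $d\ge6$, or that $d\in\{4,5\}$ and (C) holds. Then*

$$\boxed{\ \pi_n\to\gamma_*\ \text{ weakly in probability},\qquad n^{2/(d-1)}\mathcal E_n\to B\ \text{ in }L^1.\ }$$

*For $d\ge6$, both convergences also hold almost surely. The plan $\gamma_*$ is optimal between $\mu$ and $\nu$, and gives zero mass to the graph of every Borel map.*

*Proof.* Proposition 5.1 with $g=0$ shows that the negative part of $h^{-2}\mathcal E_n-B$ tends to zero in probability. It is bounded by $B$, so it tends to zero in $L^1$. Propositions 4.1 and 4.3 then give $h^{-2}\mathcal E_n\to B$ in $L^1$.

Let $g$ be continuous with $0\le g\le1$, and let $\varepsilon\in(0,1)$. Apply Proposition 5.1 to $\varepsilon g$ and subtract $h^{-2}\mathcal E_n$. For every $\delta>0$, with probability tending to $1$,

$$\int g\,d\pi_n\ge\int\frac{b_\theta(\varepsilon g_\theta)-b_\theta(0)}{\varepsilon}\,d\theta-\delta.$$

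The integrand lies between $0$ and $\rho(\theta)$. By (3.2), the integral tends to $\int g\,d\gamma_*$ as $\varepsilon\downarrow0$. Applying the same argument to $1-g$ proves that $\int g\,d\pi_n\to\int g\,d\gamma_*$ in probability. All the plans are supported in one compact set, so weak convergence follows.

Resampling one point changes $\mathcal E_n$ by at most $C/n$. Hence

$$\mathbb P\big(|\mathcal E_n-\mathbb E\mathcal E_n|>\delta h^2\big)\le2\exp\big(-c\delta^2n^{1-4/k}\big).$$

This is summable for $k\ge5$, as is the failure probability in Proposition 5.1. The Borel–Cantelli lemma and a countable dense family of test functions give almost sure convergence.

The marginals of $\kappa_\theta$ are $\alpha_\theta,\beta_\theta$, and $E$ vanishes on the corresponding pairs of points of a ray. Thus $\gamma_*$ is an optimal plan. Finally, $\kappa_\theta\ll\alpha_\theta\otimes\beta_\theta$ and $\beta_\theta$ has no atoms, so every graph is negligible. ∎

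Taking expectations in (2.1) gives the expansion of the bias stated in the introduction. The same identity and the classical central limit theorem give the limit law of the cost.

**Corollary 6.2.** *Under the assumptions of Theorem 6.1, let $\Delta_n=W_1(\mu_n,\nu_n)-W_1(\mu,\nu)$ and $\varsigma^2=\operatorname{Var}_\mu u+\operatorname{Var}_\nu u$. Then*

$$\begin{aligned}
\sqrt n\,\Delta_n&\Rightarrow\mathcal N(0,\varsigma^2)&&\text{if }d=4,\\
\sqrt n\,\Delta_n&\Rightarrow\mathcal N(B,\varsigma^2)&&\text{if }d=5,\\
n^{2/(d-1)}\Delta_n&\to B\quad\text{in }L^1&&\text{if }d\ge6.
\end{aligned}$$

**Example 6.3 (Parallel rays).** Let $\mu=\rho\otimes\alpha$ and $\nu=\rho\otimes\beta$, where $\rho$ satisfies (C) and $\alpha,\beta$ are probability densities with compact supports in $(-\infty,0)$ and $(0,\infty)$. Here $u$ is the height, and every coupling of $\alpha,\beta$ gives an optimal plan. The stationary cost is

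$$q=\frac{|z'-z|^2}{2(t-s)}.$$

By scaling, sampling selects the same coupling $\kappa$ of $\alpha,\beta$ on every vertical line.

This coupling need not be $\alpha\otimes\beta$. Let $\beta$ put half of its mass uniformly on $[\varepsilon,2\varepsilon]$ and half on $[1,2]$, and let $\alpha$ be its reflection. Coupling the near part of each measure to the far part of the other shows that $b(0)\le C$ uniformly in $\varepsilon$. A near–near edge of length greater than $y$ costs at least $y^2/(8\varepsilon)$. Shorter edges have total intensity at most $Cy^k$, since $p_*\le1$. Hence

$$\kappa\big([-2\varepsilon,-\varepsilon]\times[\varepsilon,2\varepsilon]\big)\le C\inf_{y>0}\big(y^k+\varepsilon y^{-2}\big)\xrightarrow[\varepsilon\to0]{}0,$$

whereas the product coupling gives this set mass $1/4$.

**Example 6.4 (Radial rays).** Suppose that (H) holds, that both supports lie above height $-1$, and that $\mu,\nu$ have the same angular distribution seen from $O=(0,-1)$. Then we may take $u(x)=|x-O|$, so that $v(\theta)=\theta$ and $V=I$. Formula (2.4) becomes

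$$Q_\theta(s,t)=A\Big(\frac1{1+s}-\frac1{1+t}\Big)^{-1}.$$

A linear change of the transverse variable removes $A$. The selected coupling is therefore that of the parallel model, after the change of marks $r\mapsto r/(1+r)$.
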